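\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumitem,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lock}{\operatorname{Lock}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Df}{\mathrm{D}}
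\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}

\begin{document}

\title[Typical periodic optimization for real-analytic potentials]{Typical periodic optimization for real-analytic potentials:\\ surface diffeomorphisms and rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical real-analytic potential has a unique maximizing measure, which is periodic and stable under perturbation, for every orientation-preserving $C^3$ Axiom~A diffeomorphism of a surface and for every hyperbolic rational map. Here typical means open, dense and prevalent in the Banach space of bounded holomorphic functions on a fixed complex neighbourhood of the surface. For these systems this establishes, in the analytic category, the conjecture of Yuan \& Hunt and the prevalence form of the conjecture of Hunt \& Ott. As a consequence, the joint typical periodic optimization theorems of Hao, Huang, Jenkinson \& Li for these families, and for real quadratic polynomials, hold with real-analytic potentials.
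\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $f$ be a continuous self-map of a compact manifold $M$. The \emph{maximum ergodic average} of a continuous potential $\phi\colon M\to\R$ is
\[
Q(f,\phi)\coloneqq\max\Bigl\{\int\phi\dd\nu : \nu \text{ is an $f$-invariant Borel probability measure}\Bigr\},
\]
and the measures realising it are called \emph{maximizing}. If there is only one, and it is the equidistribution $\mu_\cO$ on a periodic orbit $\cO$, then $(f,\phi)$ has the \emph{periodic optimization property}. For a space $\cP$ of potentials, the \emph{locking set} $\Lock(f,\cP)$ consists of those $\phi$ for which a single periodic measure is the unique maximizing measure throughout a neighbourhood of $\phi$ in $\cP$. This set is open. \emph{Typical periodic optimization} (TPO) is the assertion that periodic optimization holds on an open dense subset of $\cP$. For a topological space $\cF$ of maps, \emph{Joint TPO} is the same assertion for $\cF\times\cP$.

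Hunt \& Ott \cite{HO96} conjectured, on the basis of experiments with low-dimensional chaotic maps, that periodic optimization holds for almost every member of a typical smooth family of potentials. In infinite dimensions this is expressed by \emph{prevalence} \cite{HSY92}: a Borel subset of $\cP$ is prevalent if all of its translates have full mass for one compactly supported probability measure. Yuan \& Hunt \cite{YH99} conjectured the topological counterpart for Axiom~A and expanding systems. See \cite{Je19} for a survey.

Much is known for potentials of low regularity. Contreras \cite{Co16} proved TPO for Lipschitz potentials over expanding maps, and Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ25} treated H\"older and $C^1$ potentials over hyperbolic systems. After the results of \cite{BZ16,DLZ24}, prevalence for Lipschitz potentials over subshifts of finite type was obtained by Hao, Koval \& Li \cite{HKL26}. Hao, Huang, Jenkinson \& Li \cite{HHJL25,HHJL26} introduced Joint TPO, and established it with H\"older and $C^1$ potentials for several families, among them Axiom~A diffeomorphisms with no cycles and hyperbolic rational maps.

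These results rest on perturbations concentrated at very small scales, which are not available among analytic functions. To our knowledge, the only previous theorem of this type for analytic potentials is that of Gao, Shen \& Zhang \cite{GSZ25}, for real-analytic expanding maps of the circle; its proof uses the one-dimensional structure in an essential way. The purpose of this article is to treat analytic potentials in dimension two.

\subsection{Main results}

Throughout, $M$ is a closed oriented surface, smoothly embedded in a cube $[-1,1]^N$. We write $y^\alpha$, $\alpha\in\N_0^N$, for the monomials on $\R^N$.

\begin{definition}\label{admissible}
A Banach or Fr\'echet space $\cP$, continuously embedded in $C^3(M,\R)$, is \emph{admissible} if for some $\Theta>1$ the functions $\Theta^{-|\alpha|}y^\alpha|_M$ form a bounded subset of $\cP$.
\end{definition}

The main example is the following. Suppose that $M$ is real-analytic, and let $U$ be a connected complex neighbourhood of $M$ to which the embedding extends as a bounded holomorphic map. Then the space of bounded holomorphic functions on $U$ that are real on $M$ is admissible. For the torus, embedded by sines and cosines, $U$ may be a strip of any finite width. For the Riemann sphere $\widehat\C=S^2$, it may be any bounded connected neighbourhood of $S^2$ in the complex quadric. The spaces $C^r(M,\R)$, $3\le r\le\infty$, are also admissible.

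\begin{thmx}[\bf Analytic TPO for Axiom A surface diffeomorphisms]\label{thmA}
Let $f$ be an orientation-preserving $C^3$ Axiom~A diffeomorphism of $M$, and let $\cP$ be admissible. Then $\Lock(f,\cP)$ is open, dense and prevalent in $\cP$.
\end{thmx}

\begin{thmx}[\bf Analytic TPO for hyperbolic rational maps]\label{thmB}
Let $f$ be a hyperbolic rational map of degree at least $2$, and let $\cP$ be an admissible space of functions on $\widehat\C$. Then $\Lock(f,\cP)$ is open, dense and prevalent in $\cP$.
\end{thmx}

No genericity is required of $f$. In particular, Theorem~\ref{thmA} applies to the cat map. Combining these theorems with \cite{HHJL26}, we obtain:

\begin{thmx}[\bf Joint TPO for analytic potentials]\label{thmC}
Let $\cP$ be admissible, and let $\cF$ be one of the following:
\begin{enumerate}[label=\rm(\roman*)]
\item any space of orientation-preserving $C^3$ Axiom~A diffeomorphisms of $M$ with no cycles, with a topology at least as fine as the $C^1$ topology;
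\item the space of hyperbolic rational maps of a given degree at least $2$;
\item the family $z\mapsto z^2+c$, $c\in[-2,1/4]$, acting on $\widehat\C$.
\end{enumerate}
Then $\cF\times\cP$ has the Joint TPO property.
\end{thmx}

All three results come from one statement about an explicit random power series. Fix any $\Theta>1$, let $\omega_\alpha$ be independent random variables, uniformly distributed on $[-1,1]$, and set
\begin{equation}\label{xi}
\xi\coloneqq\sum_{\alpha}\omega_\alpha\,\Theta^{-|\alpha|}y^\alpha .
\end{equation}

\begin{thmx}[\bf Almost sure locking]\label{thmD}
Let $f$ be as in Theorem~\ref{thmA} or Theorem~\ref{thmB}. For every $\phi_0\in C^3(M,\R)$, almost surely $\phi_0+\xi\in\Lock\bigl(f,C^1(M,\R)\bigr)$.
\end{thmx}

This gives a statement about parametrised families, of the kind envisaged by Hunt \& Ott.

\begin{cor}\label{families}
Let $\cF$ be as in Theorem~\ref{thmC}~(i) or (ii), and let $s\mapsto(f_s,\phi_s)$ be a continuous map from $[0,1]^k$ to $\cF\times C^3(M,\R)$. For almost every $\xi$, the pair $(f_s,\phi_s+\xi)$ has the periodic optimization property for all $s$ in a relatively open set of full Lebesgue measure.
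\end{cor}

\begin{rem}
We do not settle the conjectures for all hyperbolic systems. Dimension two is used in an essential way in Lemma~\ref{planar}, and preservation of orientation in Lemma~\ref{area}. Nonconformal expanding maps are not treated. The proof also uses monomials of unbounded degree, so it does not show that finitely many terms of \eqref{xi} would suffice.
\end{rem}

\subsection{Overview of the proof strategy}

Suppose that $\phi=\phi_0+\xi$ has an aperiodic maximizing measure $\mu$. Its support is coded by a minimal subshift $K$. If several orbits of $K$ pass through a common word, one can permute their futures cyclically. The resulting change in total Birkhoff sums is a linear functional of the potential, which we call an \emph{exchange}. If the new orbits are also very close to $K$, then the exchange almost vanishes at $\phi$. This is improbable, provided that the exchange is detected by a polynomial of moderate degree, and that there are not too many exchanges to consider. Both provisos require $K$ to be very thin. The proof has four steps.

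\smallskip
(1) Convexity of $Q(f,\cdot)$ shows that nearly maximizing measures have nearly the same moments as $\mu$. It follows that $K$ has zero entropy and contains no high powers.

\smallskip
(2) Exchanges of two orbits are detected by a fixed finite set of polynomials. They therefore satisfy a strict twist inequality, whose quality depends on the complexity of $K$.

\smallskip
(3) In dimension two, the interaction between past and future across a long word has rank two, up to a negligible error. The twist inequality then makes certain graphs of pasts and futures \emph{planar}. Euler's formula reduces the complexity of $K$, which improves the twist inequality. After a few rounds, $K$ has only $o(\log\log\log m)$ branches at length $m$.

\smallskip
(4) On so thin a set, cylinders of length $r$ can be singled out by polynomials of degree $\exp(\log^6r)$. This forces long cycles in the Rauzy graphs of $K$ to have exactly equal frequencies of short words. Comparing one such cycle with $\mu$ produces an exchange of few orbits that almost vanishes at $\phi$. The same polynomials detect this exchange, which is a contradiction.

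\begin{rem}[\bf Relation to earlier methods]
The sign of an exchange is the familiar crossing inequality of Aubry--Mather theory; for circle maps it is exploited in \cite{GS24,GSZ25}. The use of zero entropy to obtain transversality for typical potentials comes from \cite{GSZ25}. Reduction to subshifts of small entropy, and the principle that competing periodic orbits have equal word frequencies, appear in \cite{HKL26}. Cutting a periodic orbit in half at a close return is used in \cite{HLMXZ25}. Planar convex geometry is used in a different way in \cite{BHLS26}, to prove that Lyapunov maximizing measures of hyperbolic rational maps other than power maps have zero entropy.
\end{rem}

\subsection{Organisation of the article}

Section~\ref{sec:random} introduces exchanges and collects the almost sure properties of $\phi_0+\xi$. Steps (1)--(3) are carried out in Section~\ref{sec:complexity}. In Section~\ref{sec:final} we carry out step (4) and prove Theorem~\ref{thmD}, and in Section~\ref{sec:ABC} we deduce the other results. Three distortion estimates are proved in Appendix~\ref{app}.

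\subsection{Notation}

The letters $C>0$ and $\theta\in(0,1)$ denote constants that may change from line to line. They may depend on $f$, $\Theta$, the coding and the potential under consideration, but not on words or their lengths. We write $A\asymp B$ if $C^{-1}B\le A\le CB$. A polynomial on $\R^N$ has \emph{size at most} $s\ge1$ if its degree is at most $s$ and the moduli of its coefficients have sum at most $e^s$.

The shift is denoted by $\sigma$, the length of a word $W$ by $|W|$, and $x_{[i,j)}\coloneqq x_i\cdots x_{j-1}$. We write $\nu[W]$ for the mass of the cylinder of $W$. For a subshift $K$, let $p(m)$ be the number of its words of length $m$. A word of $K$ is \emph{left-special} (resp.\ \emph{right-special}) if it has at least two one-symbol extensions in $K$ to the left (resp.\ right). The \emph{Rauzy graph} $\cG_t$ has the words of $K$ of length $t$ as edges, each directed from its prefix to its suffix of length $t-1$.

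\section{Random potentials and exchange functionals}\label{sec:random}

From now on $f$ is as in Theorem~\ref{thmA}, which we call case (D), or as in Theorem~\ref{thmB}, which we call case (R). We fix $\phi_0\in C^3(M,\R)$ and write $\phi\coloneqq\phi_0+\xi$. For an invariant probability measure $\nu$, set $\delta(\nu)\coloneqq Q(f,\phi)-\int\phi\dd\nu$.

\subsection{Two consequences of convexity}

\begin{lemma}[\bf Quadratic growth]\label{growth}
Almost surely $\phi$ has a unique maximizing measure $\mu$, and there is $C$ such that
\[
\Bigl|\int P\dd\nu-\int P\dd\mu\Bigr|\le e^{Cs}\,\delta(\nu)^{1/2}
\]
for every invariant probability measure $\nu$ and every polynomial $P$ of size at most $s$.
\end{lemma}

\begin{proof}
Fix $\alpha$, write $e_\alpha\coloneqq\Theta^{-|\alpha|}y^\alpha$, and regard $Q(f,\phi)$ as a function $h$ of $\omega=\omega_\alpha\in\R$, the other coefficients being fixed. It is convex and $1$-Lipschitz, so $h''$ is a measure of mass at most $2$. Let $A_\alpha\coloneqq\sup_{r>0}h''([\omega-r,\omega+r])/r$. By the Hardy--Littlewood maximal inequality, $A_\alpha>A$ with probability at most $C/A$. By the Borel--Cantelli lemma, almost surely $A_\alpha\le C2^{|\alpha|}$ for all $\alpha$. Then $h$ is differentiable at $\omega$, and for all $r\in\R$ and all $\nu$,
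\[
h(\omega)-\delta(\nu)+r\int e_\alpha\dd\nu\le h(\omega+r)\le h(\omega)+rh'(\omega)+A_\alpha r^2 .
\]
Optimizing in $r$ gives $\bigl|\int e_\alpha\dd\nu-h'(\omega)\bigr|\le2(A_\alpha\delta(\nu))^{1/2}$. So all maximizing measures have the same moments, and the estimate follows by linearity.
\end{proof}

The next lemma is proved in the same way as its analogue on the circle (cf.~\cite{CLT01,GSZ25}).

\begin{lemma}\label{locking}
Almost surely, if $\phi$ has a periodic maximizing measure then $\phi\in\Lock\bigl(f,C^1(M,\R)\bigr)$.
\end{lemma}

\begin{proof}
There are countably many periodic orbits, all hyperbolic. Fix one of them, $\cO$, and let $\mathcal C\subseteq C^1(M,\R)$ be the closed convex cone of potentials maximized by $\mu_\cO$. An interior point of $\mathcal C$ has no other maximizing measure, so it belongs to the locking set.

Let $V$ be a small neighbourhood of $\cO$. If an orbit segment $z_0,\dots,z_n$ stays in $V$, then $z_i$ follows $\cO$ to within $C\theta^{\min\{i,n-i\}}$. Hence $\bigl|\int\psi\dd\nu-\int\psi\dd\mu_\cO\bigr|\le C\|\psi\|_{C^1}\,\nu(M\smallsetminus V)$ for all invariant $\nu$. Consequently a smooth nonpositive function that vanishes on $\cO$ and equals $-1$ outside $V$ is interior to $\mathcal C$, and so is some polynomial $P$. If $\psi\in\mathcal C$ and $r>0$, then $\psi+rP$ is interior to $\mathcal C$. Each line parallel to $P$ therefore meets $\partial\mathcal C$ at most once. Conditioning on the coefficients with $|\alpha|>\deg P$ and using Fubini's theorem, we see that almost surely $\phi\notin\partial\mathcal C$.
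\end{proof}

\subsection{Codings}

By a \emph{coding} we mean an infinite irreducible two-sided one-step subshift of finite type $\Sigma$, together with a H\"older map $\pi$ from $\Sigma$ to the nonwandering set $\Omega(f)$, such that $\pi\circ\sigma=f\circ\pi$ and the following hold. In case (D), $\pi$ is injective. In case (R), $\pi(x)$ is an injective function of $(x_n)_{n\ge0}$. In both cases, the images of one-symbol cylinders have diameter less than a small constant depending only on $f$. We write $\pi_n\coloneqq\pi\circ\sigma^n$.

\begin{lemma}\label{coding}
There is a countable family of codings such that every infinite minimal set of $f$ equals $\pi(K)$ for one of them and for some infinite minimal subshift $K\subseteq\Sigma$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be an infinite minimal set. It is a hyperbolic set of saddle type in case (D), and lies in the Julia set in case (R). By Ma\~n\'e \cite{Ma79}, a compact metric space carrying a minimal expansive homeomorphism is totally disconnected. This applies to $\Lambda$ in case (D), and to its natural extension in case (R).

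In case (R), $\Lambda$ itself is then totally disconnected. Otherwise, iterate smaller and smaller nontrivial continua in $\Lambda$ until they first reach a fixed small diameter, and take Hausdorff limits. This gives continua $D_j\subseteq\Lambda$ with $f(D_{j+1})=D_j$ and $D_0$ nontrivial, whose inverse limit is a nontrivial continuum in the natural extension.

Cover $\Lambda$ by finitely many small open sets with disjoint closures, each a finite union of sets from a fixed countable base. The itineraries of full orbits in $\Lambda$ form a minimal subshift $K$. By shadowing and expansivity, if $n$ is large then every sequence whose words of length $n$ occur in $K$ is the itinerary of a unique full orbit. These sequences form an irreducible subshift of finite type, and a higher block presentation of it (with forward blocks in case (R)) is a coding. It is determined by finitely many data from countable sets.
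\end{proof}

Fix a coding, and a word $W$ of $\Sigma$ of length $m\ge1$. A \emph{past} $a$ and a \emph{future} $b$ of $W$ are one-sided sequences with $aWb\in\Sigma$, where $W$ occupies $[0,m)$. Every past can be combined with every future. Choose one such point $x$, and for $0\le n\le m$ set
\[
u_n\coloneqq\bigl\|\Df f^{m-n}|_{E^u(\pi_nx)}\bigr\|^{-1},\qquad s_n\coloneqq\bigl\|\Df f^{n}|_{E^s(\pi_0x)}\bigr\| .
\]
In case (R), $E^u$ is the whole tangent space and $s_n$ is not used. By bounded distortion,
\begin{equation}\label{sizes}
|\pi_n(aWb)-\pi_n(aWb')|\le Cu_n,\qquad |\pi_n(aWb)-\pi_n(a'Wb)|\le Cs_n .
\end{equation}
The first distance is $\asymp u_n$ if $b$ and $b'$ begin with different symbols, and it decays exponentially as $n\to-\infty$. In case (D) the second has the symmetric properties; in case (R) it vanishes for $n\ge0$. Define
\[
c(W)\coloneqq\sum_{n=0}^m s_nu_n\ \text{ in case (D)},\qquad c(W)\coloneqq u_0\ \text{ in case (R)}.
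\]
It follows from the chain rule that
\begin{equation}\label{cW}
c(W)\ge e^{-C|W|}\quad\text{and}\quad c(UWV)\le C\theta^{|U|+|V|}c(W).
\end{equation}

\subsection{Exchanges}

\begin{definition}
Let $k\ge2$. A \emph{$k$-exchange} $\Gamma$ over $W$ consists of pasts $a_i$ and futures $b_i$ of $W$, indexed by $i\in\Z/k\Z$. It acts on Lipschitz functions $\psi$ on $\pi(\Sigma)$ by
\[
\Gamma(\psi)\coloneqq\sum_{n\in\Z}\Gamma_n(\psi),\qquad
\Gamma_n(\psi)\coloneqq\sum_{i}\bigl[\psi(\pi_n(a_iWb_i))-\psi(\pi_n(a_iWb_{i+1}))\bigr].
\]
A $2$-exchange is \emph{reduced} if $a_1,a_2$ end with different symbols and $b_1,b_2$ begin with different symbols.
\end{definition}

A $2$-exchange with $a_1\ne a_2$ and $b_1\ne b_2$ becomes reduced, without changing the functional, when $W$ is enlarged as far as possible. We call the enlarged word its \emph{common word}. The next three lemmas are proved in Appendix~\ref{app}.

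\begin{lemma}\label{upper}
For every $k$-exchange over $W$ and every $\psi\in C^2(M,\R)$, we have $\sum_n|\Gamma_n(\psi)|\le Ck\|\psi\|_{C^2}\,c(W)$. Altering the pasts and futures, while keeping the $L$ symbols of each that are nearest to $W$, changes $\Gamma(\psi)$ by at most $Ck\theta^L\|\psi\|_{C^2}\,c(W)$.
\end{lemma}

\begin{lemma}[\bf Rank two]\label{ranktwo}
Let $\psi\in C^3(M,\R)$. For every word $Z$ there are $\R^2$-valued functions $\bp$ and $\bq$, defined on the pasts and on the futures of $Z$ respectively, such that every $2$-exchange over $Z$ with common word $W$ satisfies
\[
\bigl|\Gamma(\psi)-\langle\bp(a_1)-\bp(a_2),\,\bq(b_1)-\bq(b_2)\rangle\bigr|\le C\|\psi\|_{C^3}\,|W|\,\theta^{|Z|}c(W).
\]
\end{lemma}

\begin{lemma}\label{area}
In case (D) there are $\psi\in C^2(M,\R)$ and $\ell_*\in\N$ such that $|\Gamma(\psi)|\ge c(W)$ for every reduced $2$-exchange over a word $W$ with $c(W)>e^{\ell_*}\max\{u_0,s_{|W|}\}$.
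\end{lemma}

For the remaining exchanges, a function supported on one cylinder is an effective test. In case (R), cylinders are always understood to involve only nonnegative coordinates. Thus in both cases the indicator $1_X$ of a cylinder $X$ is a locally constant function on $\pi(\Sigma)$.

\begin{lemma}\label{detect}
There is $C_0$ with the following property. Let $\Gamma$ be a $k$-exchange over a word $W$ of length $m$, and let $\ell\ge\log k$ and $r$ be integers with $C_0\ell<r\le m/2$. Suppose that
\begin{enumerate}[label=\rm(\roman*)]
\item the last $\ell$ symbols of the $a_i$ form $k$ distinct words, and so do the first $\ell$ symbols of the $b_i$;
\item no subword of $W$ of length $r$ has a period at most $C_0\ell$;
\item in case (D), $c(W)\le e^\ell\max\{u_0,s_m\}$.
\end{enumerate}
Then $|\Gamma(y1_X)|\ge e^{-C_0\ell}c(W)$ for some coordinate function $y$ of $\R^N$ and some cylinder $X$ involving only coordinates in $[-2r,2r]$.
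\end{lemma}

\begin{proof}
Let $U$ be the word formed by the last $\ell$ symbols of $a_1$ followed by $W_{[0,r)}$. Suppose that $U$ occurs in $a_iW$ at the positions $[j-\ell,j+r)$, where $-C_0\ell\le j<\ell$. If $j\ne0$ then $W_{[0,r)}$ has period $|j|$, contrary to (ii). So $j=0$, and then $i=1$ by (i).

In case (R), let $X\coloneqq\{x:x_{[0,r+\ell)}=U\}$. The terms $\Gamma_n(y1_X)$ with $n\ge0$ vanish. For $n<0$, whether $\sigma^n(a_iWb)\in X$ does not depend on $b$. By the previous paragraph, the only remaining term with $n\ge-\ell-C_0\ell$ is
\[
y(\pi_{-\ell}(a_1Wb_1))-y(\pi_{-\ell}(a_1Wb_2)).
\]
By (i), its modulus is at least $e^{-C\ell}c(W)$ for a suitable $y$. The earlier terms total at most $Ck\theta^{C_0\ell}c(W)$. The claim follows if $C_0$ is large.

In case (D), reversing time if necessary, we may assume that $c(W)\le e^\ell u_0$. Let $X\coloneqq\{x:x_{[-r-\ell,0)}=U\}$. As before, the terms with $n<r+\ell$ consist of one term at $n=r$, of modulus at least $e^{-C\ell}u_r$ for a suitable $y$, and a remainder of at most $Ck\theta^{C_0\ell}u_r$. For $n\ge r+\ell$, whether $\sigma^n(aWb)\in X$ does not depend on $a$, and if $n\le m$ it does not depend on $b$ either. By Lemma~\ref{upper} and \eqref{sizes}, these terms total at most $Ck\,c(W)\le Cke^\ell\theta^ru_r$. So for large $C_0$ we obtain $|\Gamma(y1_X)|\ge\frac12e^{-C\ell}u_r\ge c(W)$.
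\end{proof}

\subsection{Exchanges rarely vanish}

The following count is a consequence of the bound on Lempel--Ziv parsings in \cite{RRRS13} (see also \cite{SM26}).

\begin{lemma}\label{count}
Let $P\colon\N\to\R_+$ and $m\ge2$. The number of words of length $m$ that have at most $P(j)$ distinct subwords of each length $j$ is at most
\[
\exp\Bigl(C\log^2m\,\Bigl(1+\max_{j\le m}\frac{\min\{P(4j),m\}}{j}\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Parse the word from left to right into phrases, each (except perhaps the last) being the shortest word at the current position that has no occurrence starting earlier. Each phrase is specified by an earlier position, a length and a symbol. Consider the phrases with length in $[j,2j)$. There are at most $m/j$ of them. If one starts at position $i$, then the subwords of length $4j$ starting at $i-j+1,\dots,i$ contain it, and so are first occurrences. These starting positions are different for different phrases. Allowing for the ends of the word, there are at most $P(4j)/j+C$ such phrases. Now sum over $j=1,2,4,\dots$.
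\end{proof}

We shall use the following countable list of pairs $(\cL,\kappa)$. In each, $\cL$ is a set of words of $\Sigma$ that contains at most $e^{\kappa(m)}$ words of length $3m$ for all large $m$.
\begin{enumerate}[label=(L\arabic*)]
\item $\cL$ is the language of a subshift of finite type in $\Sigma$ with entropy less than a rational $\ve$, and $\kappa(m)=3\ve m$.
\item $\cL$ is defined by the bound $P(j)=A\exp(j^{1/20})$, and $\kappa(m)=m/\log^{12}m$.
\item $\cL$ is defined by the bound $P(j)=Aj^{4/3}$, and $\kappa(m)=m^{2/5}$.
\item $\cL$ is defined by the bound $P(j)=Aj\log^A(j+2)$, and $\kappa(m)=\log^{A+3}m$.
\end{enumerate}
In the last three items $A\in\N$, the bound is on the number of subwords of length $j$, and the count follows from Lemma~\ref{count}. (For (L2), separate the ranges $j\le\log^{15}m$ and $j>\log^{15}m$.)

Set $\|\Gamma\|\coloneqq\max_\alpha\Theta^{-|\alpha|}|\Gamma(y^\alpha)|$. For every polynomial $P$ of size at most $s$,
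\begin{equation}\label{norm}
|\Gamma(P)|\le e^{Cs}\|\Gamma\| .
\end{equation}

\begin{lemma}\label{BC}
Almost surely the following holds for every coding from Lemma~\ref{coding} and every pair $(\cL,\kappa)$ in the list. If $m$ is large enough, $k\ge2$, and $\Gamma$ is a $k$-exchange over a word $W$ of length $m$ with $(a_iWb_i)_{[-m,2m)}\in\cL$ for all $i$, then
\[
|\Gamma(\phi)|\ge e^{-2k\kappa(m)}\|\Gamma\|-Ck\theta^mc(W).
\]
\end{lemma}

\begin{proof}
For each $k$-tuple of words of length $3m$ in $\cL$ with a common middle third, fix one exchange $\Gamma^0$ realising it. Condition on all coefficients except one at which the maximum defining $\|\Gamma^0\|$ is attained. Then $|\Gamma^0(\phi)|<e^{-2k\kappa(m)}\|\Gamma^0\|$ with probability at most $e^{-2k\kappa(m)}$. There are at most $e^{k\kappa(m)}$ tuples, and $\kappa(m)\ge\log m$ for large $m$, so these probabilities are summable over all tuples, $k$ and $m$. Now apply the Borel--Cantelli lemma, and compare $\Gamma$ with $\Gamma^0$ using Lemma~\ref{upper}.
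\end{proof}

\section{Twist, planarity, and the complexity of maximizing measures}\label{sec:complexity}

Fix $\phi$ satisfying the conclusions of Lemmas~\ref{growth}, \ref{locking} and~\ref{BC}. In this section and the next, we \emph{assume that its maximizing measure $\mu$ is not periodic}, and work towards a contradiction.

By the Ma\~n\'e lemma (see \cite[Lemmas~3.5 and~4.5]{HHJL26}), there are Lipschitz functions $w$ and $\widetilde\phi\ge0$ on $\Omega(f)$ with
\begin{equation}\label{mane}
\phi=Q(f,\phi)-\widetilde\phi+w\circ f-w .
\end{equation}
The function $\widetilde\phi$ vanishes on $\supp\mu$, so every invariant measure carried by $\supp\mu$ is maximizing. Hence $\supp\mu$ is uniquely ergodic, and therefore minimal. Write $\supp\mu=\pi(K)$ as in Lemma~\ref{coding}, and denote the unique invariant measure of $K$ by $\mu$ as well. Special words and Rauzy graphs refer to $K$.

If $\nu$ is an invariant probability measure on $\Sigma$, and all words of length $t$ charged by $\nu$ are words of $K$, then $\delta(\pi_*\nu)=\int\widetilde\phi\circ\pi\dd\nu\le C\theta^t$. By Lemma~\ref{growth}, for $P$ of size at most $s$,
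\begin{equation}\label{moments}
\Bigl|\int P\circ\pi\dd\nu-\int P\circ\pi\dd\mu\Bigr|\le e^{Cs}\theta^t .
\end{equation}
This applies in particular to the periodic measure defined by a cycle of $\cG_t$.

We say that an exchange \emph{lies in $K$} if $a_iWb_i\in K$ for all $i$. It is \emph{$L$-closed} if in addition $(a_iWb_{i+1})_{[-L,|W|+L)}$ is a word of $K$ for all $i$.

\begin{lemma}\label{sign}
If a $k$-exchange over $W$ lies in $K$, then $\Gamma(\phi)\ge0$. If it is $L$-closed, then also $\Gamma(\phi)\le Ck\theta^Lc(W)$.
\end{lemma}

\begin{proof}
Exchanges annihilate constants and Lipschitz coboundaries. So by \eqref{mane},
\[
\Gamma(\phi)=\sum_{n,i}\widetilde\phi(\pi_n(a_iWb_{i+1}))\ge0 .
\]
If $\Gamma$ is $L$-closed, we can alter the pasts and futures beyond the $L$ symbols nearest to $W$ so that $a_i'Wb_{i+1}'\in K$ for all $i$. The new exchange is nonpositive at $\phi$, and Lemma~\ref{upper} applies.
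\end{proof}

\begin{lemma}\label{finite}
There are $m_0$ and a finite set $\mathcal E$ of polynomials such that $\max_{P\in\mathcal E}|\Gamma(P)|\ge c(W)$ for every reduced $2$-exchange over a word $W$ of $K$ with $|W|\ge m_0$.
\end{lemma}

\begin{proof}
Let $\ell\coloneqq\ell_*$ in case (D), and $\ell\coloneqq1$ in case (R). Since $K$ has no periodic point, there is $r>C_0\ell$ such that no word of $K$ of length $r$ has a period at most $C_0\ell$. Let $m_0\coloneqq2r$. Then Lemma~\ref{area} or Lemma~\ref{detect} applies to each of the exchanges in question. Only finitely many test functions arise, and each extends to a $C^2$ function on $M$. By Lemma~\ref{upper}, we may replace them by $C^2$-close polynomials, and then rescale.
\end{proof}

\subsection{Entropy and powers}

\begin{lemma}\label{entropy}
The subshift $K$ has zero entropy.
\end{lemma}

\begin{proof}
Suppose that its entropy $h$, which equals that of $\mu$, is positive. Fix a small $\ve>0$ and a word $Z$ of $K$ of length $m_0$, and let $n$ be large. Let $E$ be the set of pairs $(A,B)$ of words of length $n$ with $\mu[AZB]\ge e^{-(2h+\ve)n}$. The Shannon--McMillan--Breiman theorem gives $\card E\ge e^{(2h-2\ve)n}$, and $p(n)\le e^{(h+\ve)n}$.

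By the Cauchy--Schwarz inequality, applied twice, there are at least $(\card E)^4/p(n)^4\ge e^{(4h-12\ve)n}$ quadruples $(A_1,A_2,B_1,B_2)$ with all $(A_i,B_j)\in E$. Let $\eta\coloneqq20\ve/h$. Discard those in which $A_1,A_2$ have a common suffix, or $B_1,B_2$ a common prefix, of length $\lceil\eta n\rceil$. At most $2e^{(4h-\eta h+4\ve)n}$ are discarded, so at least $e^{(4h-13\ve)n}$ remain. A given pair $(A,B)\in E$ occurs in at most $4p(n)^2$ of them, that is, in a proportion at most $4e^{16\ve n}\mu[AZB]$.

Complete each remaining quadruple to a $2$-exchange $\Gamma$ over $Z$. Its common word is a word of $K$ with length in $[m_0,3\eta n]$. By Lemma~\ref{finite} and \eqref{cW}, there is $P\in\mathcal E$ for which the average of $|\Gamma(P)|$ is at least $e^{-C\eta n}$. Interchanging $B_1$ and $B_2$ where necessary, we may assume that always $\Gamma(P)\ge0$.

For a word $V$ of length $n$, take the number of its occurrences in $A_1ZB_1$ and $A_2ZB_2$, subtract the number in $A_1ZB_2$ and $A_2ZB_1$, and let $\tau(V)$ be the average of this difference over the quadruples. Then $\tau$ is a signed circulation on $\cG_n$ of total mass zero. Since
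\[
\sum_{A,B}\mu[AZB]\cdot\card\{\text{occurrences of $V$ in $AZB$}\}\le3n\,\mu[V],
\]
we have $|\tau(V)|\le e^{17\ve n}\mu[V]$. So there is an invariant Markov probability measure $\nu$ on $\Sigma$ with $\nu[V]=\mu[V]+e^{-17\ve n}\tau(V)$ for all words $V$ of length $n$. Approximating $P\circ\pi$ by a function of $n$ consecutive symbols, we get
\[
\int P\circ\pi\dd\nu-\int P\circ\pi\dd\mu\ge e^{-17\ve n-C\eta n}-Cn\theta^n .
\]
For small $\ve$ this contradicts \eqref{moments}.
\end{proof}

\begin{lemma}\label{powers}
A word of $K$ with period $q$ has length at most $Cq\log2q$.
\end{lemma}

\begin{proof}
We may assume that $q$ is the least period and that the length is $t+q$ with $t>2q(1+\log_2q)$. Then there is a periodic orbit $\cO\subseteq\Sigma$ with $q$ points, all of whose words of length $t$ are words of $K$.

Starting from the empty word $U_0$, let $n_j$ be the number of points of $\cO$ that begin with $U_j$, and let $U_{j+1}$ be a one-symbol right extension of $U_j$ in $K$ that minimises $n_{j+1}$. Stop when $n_j=0$ or $j=t$. If $U_j$ is right-special then $n_{j+1}\le n_j/2$, and otherwise $n_{j+1}=n_j$.

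Suppose that none of $U_i,\dots,U_{j-1}$ is right-special, so that every occurrence of $U_i$ in $K$ continues as $U_j$. Two occurrences of $U_i$ in $\cO$ lie at some distance $e\le q/n_i$. If $e\le j-i$, then every occurrence of $U_i$ in $K$ would be followed by another at distance $e$, and $K$ would contain a periodic point. Hence $j-i<q/n_i$, and $n_i+\dots+n_j\le2q$. It follows that $\sum_jn_j\le2q(1+\log_2q)<t$. So the process stops at a word $U$ of $K$ that does not occur in $\cO$.

The polynomial $P(y)\coloneqq\prod_{z\in\cO}|y-\pi(z)|^2$ has size at most $Cq$ and vanishes on $\pi(\cO)$. If $x$ and $z$ differ at a position $j\ge0$, then $|\pi(x)-\pi(z)|\ge e^{-C(j+1)}$. So $P\circ\pi\ge\exp(-C\sum_jn_j)$ on the cylinder of $U$. The graph $\cG_t$ is strongly connected, so some cycle of length at most $p(t)$ uses an edge beginning with $U$. Applying \eqref{moments} to this cycle and to $\cO$ gives
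\[
e^{-Cq\log2q}/p(t)\le2e^{Cq}\theta^t .
\]
The claim now follows from Lemma~\ref{entropy}.
\end{proof}

\subsection{Counting branches}

For $m\ge3$, set $\gamma(m)\coloneqq\lceil m/\log^2m\rceil$. Let $\beta^-(m)$ be the number of distinct prefixes of length $m-\gamma(m)$ of left-special words of length $m$. Define $\beta^+(m)$ in the same way using suffixes of right-special words, and let $\beta\coloneqq\max\{\beta^-,\beta^+\}$. Thus $\beta$ counts branches of special words, disregarding short offshoots.

\begin{lemma}\label{tree}
Let $W$ be a word of $K$ of sufficiently large length $m$. There are at most $\beta(m)$ words $V$ with $|V|\le2\gamma(m)$ such that $WV$ is right-special, and at most $\beta(m)$ such that $VW$ is left-special. Moreover,
\begin{equation}\label{increment}
p(m+1)-p(m)\le C\beta(m)\,\beta(m-\gamma(m)).
\end{equation}
\end{lemma}

\begin{proof}
If $WV$ is right-special, then its suffix of length $m-\gamma(m)$ takes one of at most $\beta(m)$ values. Two different words $V$ giving the same value would have different lengths. Then a subword of $W$ of length at least $m/2$ would have a period at most $2\gamma(m)$, contrary to Lemma~\ref{powers}. The second assertion is symmetric.

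A left-special word of length $m$ consists of one of at most $\beta(m)$ prefixes, followed by $\gamma(m)$ symbols. The tree of right extensions of that prefix has at most $\beta(m-\gamma(m))$ branching nodes up to this depth. This proves \eqref{increment}.
\end{proof}

Call an eventually nondecreasing function $\lambda$ a \emph{twist bound} if, for all large $m$, every reduced $2$-exchange lying in $K$ over a word $W$ of length $m$ satisfies
\begin{equation}\label{twist}
\Gamma(\phi)\ge e^{-\lambda(m)}c(W).
\end{equation}
By Lemma~\ref{finite} and \eqref{norm}, such an exchange has $\|\Gamma\|\ge c(W)/C$. Lemmas~\ref{BC} and~\ref{sign} therefore give the following.

\begin{lemma}\label{twistlemma}
Let $(\cL,\kappa)$ be one of the pairs (L1)--(L4), with $\ve$ sufficiently small in the case of (L1). If all words of $K$ belong to $\cL$, then $5\kappa$ is a twist bound.
\end{lemma}

The next lemma is the reason for the restriction to dimension two.

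\begin{lemma}[\bf Planarity]\label{planar}
Consider a finite bipartite graph with vertex classes $\mathbf A$ and $\mathbf V$, in which every vertex of $\mathbf V$ has degree at least $2$. Suppose that there are points $\bp_A,\bq_V\in\R^2$ such that
\[
\langle\bp_A-\bp_{A'},\,\bq_V-\bq_{V'}\rangle>0
\]
for all edges $(A,V)$ and $(A',V')$ with $A\ne A'$ and $V\ne V'$. Then the graph has at most $6\card\mathbf A$ edges.
\end{lemma}

\begin{proof}
The hypotheses imply that the points $\bq_V$ are distinct. Let $H_A$ be the convex hull of the points $\bq_V$ with $V$ adjacent to $A$. For $A\ne A'$, the functional $\langle\bp_A-\bp_{A'},\cdot\rangle$ is larger at each neighbour of $A$ than at each different neighbour of $A'$. So $A$ and $A'$ have at most one common neighbour. If they have none, then $H_A\cap H_{A'}=\emptyset$. If they have one, $V$ say, then $H_A\cap H_{A'}=\{\bq_V\}$, and $\bq_V$ is an extreme point of both sets.

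For each $A$ of degree at least $2$, join a point of the relative interior of $H_A$ to the neighbours of $A$ by straight segments. These segments do not cross, so the graph is planar. It has no cycle of length less than $6$, so by Euler's formula its number $e$ of edges is at most $\frac32(\card\mathbf A+\card\mathbf V)$. Since $\card\mathbf V\le e/2$, the claim follows.
\end{proof}

\begin{prop}\label{recursion}
Let $\lambda$ be a twist bound with $\log m\le\lambda(m)\le m/\log^9m$ for large $m$. For every large $m$ there is $m'\asymp\lambda(m)\log^3m$ such that
\[
\log\beta(m)\le\Bigl(1+\frac{C}{\log^2m'}\Bigr)\bigl(\log\beta(m')+C\bigr).
\]
\end{prop}

\begin{proof}
The statements that we use are symmetric in past and future, so we may assume that $\beta(m)=\beta^-(m)$. Write $\beta\coloneqq\beta(m)$ and $\gamma\coloneqq\gamma(m)$, and set
\[
g\coloneqq\lceil\lambda(m)\log m\rceil,\qquad D\coloneqq g\lceil\log^2m\rceil .
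\]
Then $D=o(\gamma)$. Choose $\beta$ pairs $(x,x')$ of points of $K$, with $x_{-1}\ne x'_{-1}$ and $x_{[0,m)}=x'_{[0,m)}$, such that the words $x_{[0,m-\gamma)}$ are distinct. Let $\cS$ consist of the $D\beta$ pairs obtained from these by applying $\sigma^r$, $0\le r<D$. The two members of each pair in $\cS$ agree on $[0,m-D)$ and differ somewhere in $[-D,0)$.

\smallskip
\emph{Step 1. Thinning.} We consider three coarse words of a point $x$, each with a fine version:
\[
x_{[0,j)}\ \text{and}\ x_{[0,j+g)};\qquad
x_{[0,z-\gamma(4D))}\ \text{and}\ x_{[0,z)};\qquad
x_{[-i,z)}\ \text{and}\ x_{[-i-g,z)} .
\]
Let $x$ be a uniformly random member of a uniformly random pair in $\cS$. Every function of $x$ has Shannon entropy at most $\log(2D\beta)$. By the pigeonhole principle, we can successively choose $j\in[m-\gamma,m-\gamma+D]$, $z\in[D,2D]$ and $i\in[D,2D]$ so that each fine word has conditional entropy at most $C\log(2D\beta)/\log^2D$ given the corresponding coarse word.

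For each coarse word of each type, independently select one fine version according to its conditional distribution. Retain a pair if all the fine words of both its members have been selected. This involves four independent selections, since the two members have the same words of the first two types and different coarse words of the third. By Jensen's inequality, for some selection the set $\cS'$ of retained pairs satisfies
\begin{equation}\label{thinned}
\card\cS'\ge D\beta\,(2D\beta)^{-C/\log^2D}.
\end{equation}
Among the members of pairs in $\cS'$, each coarse word determines its fine version.

\smallskip
\emph{Step 2. The graphs.} Fix a word $Z$ that equals $x_{[0,z)}$ for some pair in $\cS'$. Each member $x$ of such a pair defines an edge from $A=x_{[-i,0)}$ to $V=x_{[0,j)}$. This gives a bipartite graph with classes $\mathbf A_Z$ and $\mathbf V_Z$, in which every $V$ has degree at least $2$. For each $A$ choose a past $a_A$ of $Z$ compatible with the fine version of $AZ$, and for each $V$ a future $b_V$ of $Z$ compatible with the fine version of $V$.

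Let $(A,V)$ and $(A',V')$ be edges with $A\ne A'$ and $V\ne V'$. Points of $K$ defining them form a $2$-exchange over $Z$ that lies in $K$. Its common word $W$ lies within $[-i,j)$, so $D\le|W|\le m$. Replace its pasts and futures by $a_A,a_{A'},b_V,b_{V'}$, which keeps at least $g$ symbols on each side of $W$. Let $\bp$ and $\bq$ be given by Lemma~\ref{ranktwo} for $\phi$ and $Z$. By \eqref{twist} and Lemmas~\ref{upper} and~\ref{ranktwo},
\[
\langle\bp(a_A)-\bp(a_{A'}),\,\bq(b_V)-\bq(b_{V'})\rangle\ge\bigl(e^{-\lambda(m)}-C\theta^g-Cm\theta^D\bigr)c(W)>0 .
\]
By Lemma~\ref{planar}, the graph has at most $6\card\mathbf A_Z$ edges.

\smallskip
\emph{Step 3. Counting.} Read from right to left, the neighbours of a vertex $V$ are the leaves of a tree. A pair in $\cS'$ with $x_{[0,j)}=V$, obtained by applying $\sigma^r$, gives the branching node $x_{[-r,0)}$ of this tree. Since $j\ge m-\gamma$, this node and $V$ determine the pair. A tree has fewer branching nodes than leaves, so
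\[
\card\cS'\le6\sum_Z\card\mathbf A_Z\le C\card\{(U,Z):|U|<i,\ UZ\text{ is left-special}\},
\]
where $Z$ ranges over the words considered in Step~2. Each such $Z$ is determined by its prefix of length $z-\gamma(4D)$. So $(U,Z)$ is determined by $n\coloneqq|UZ|\in[D,4D]$ and the prefix of $UZ$ of length $n-\gamma(n)$. Hence $\card\cS'\le CD\beta(m')$ for some $m'\in[D,4D]$. Together with \eqref{thinned}, this proves the proposition.
\end{proof}

\begin{prop}\label{thin}
We have $p(m)\le Cm\log^C(m+2)$ and $\beta(m)=o(\log\log\log m)$.
\end{prop}

\begin{proof}
By Lemma~\ref{entropy}, $K$ is contained in subshifts of finite type of arbitrarily small entropy. By (L1), every function $m\mapsto\ve m$, $\ve>0$, is a twist bound.

Fix $\ve>0$, let $m$ be large, and set $g\coloneqq\lceil\ve m\rceil$. To each left-special word of length $m$ assign its first $g$ symbols, its last $g$ symbols, and two left extensions of length $g$ that end with different symbols. Suppose that two different words have the same data. Their longest common prefix then has length in $[g,m-g]$, and carries a reduced $g$-closed $2$-exchange. This contradicts Lemma~\ref{sign} and a twist bound $\ve'm$ with $\ve'$ much smaller than $\ve$. Hence $p(m+1)-p(m)\le Cp(g)^4$, so that
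\[
\log p(m)\le4\log p(\lceil\ve m\rceil)+C\log m .
\]
Choosing $\ve$ small gives $\log p(m)=O(m^{1/21})$.

We now use Proposition~\ref{recursion} three times. Each time we iterate the passage from $m$ to $m'$ until a bounded length is reached. Since $m'\le m/2$, the factors $1+C/\log^2m'$ have bounded product. So $\log\beta(m)\le C(1+I)$, where $I$ is the number of iterations.

First, the words of $K$ belong to a set (L2), so $5m/\log^{12}m$ is a twist bound. Then $m'\le m/\log m$ and $I=o(\log m)$. So $\beta(m)=m^{o(1)}$, and $p(m)\le m^{1+o(1)}$ by \eqref{increment}.

Second, the words of $K$ therefore belong to a set (L3). Then $m'\le m^{1/2}$ and $I=O(\log\log m)$. So $\beta(m)\le\log^Cm$ for large $m$, and \eqref{increment} gives the stated bound on $p$.

Third, the words of $K$ therefore belong to a set (L4). Then $m'\le\log^Cm$, so $I$ grows more slowly than any iterated logarithm of $m$. This gives the stated bound on $\beta$.
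\end{proof}

\section{Localisation by polynomials: proof of Theorem~\ref{thmD}}\label{sec:final}

We keep the assumptions of Section~\ref{sec:complexity}.

\begin{lemma}[\bf Localisation]\label{local}
Let $r$ be large, $\rho\coloneqq e^{-r^2}$, and let $X$ be a cylinder involving only coordinates in $[-r,r]$. There is a polynomial $\chi$ of size at most $\exp(\log^6r)$ that is $\rho^7$-close in $C^2$ to $1$ on the $\rho$-neighbourhood of $\pi(K\cap X)$ in $\R^N$, and to $0$ on the $\rho$-neighbourhood of $\pi(K\smallsetminus X)$.
\end{lemma}

\begin{proof}
Set $R\coloneqq r^2$, and let $Y$ be the $2\rho$-neighbourhood of $\pi(K)$. Fix $z=\pi(x)$ with $x\in K$. By Lemma~\ref{tree} and Proposition~\ref{thin}, only $O(\log^4r)$ of the words $x_{[0,j)}$, $j\le CR$, are right-special, because $O(\log^3r)$ intervals $[m,m+2\gamma(m)]$ cover all large lengths up to $CR$. Likewise only $O(\log^4r)$ of the words $x_{[-i,0)}$, $i\le CR$, are left-special.

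If $x'\in K$, then $|\pi(x')-z|$ is comparable either to a constant, or to an unstable distance determined by such a right-special word, or (in case (D)) to a stable distance determined by such a left-special word, or else it is less than $\rho$. So only $O(\log^4r)$ integers $n\le R/4$ have the property that the shell $\{e^{-n-1}<|y-z|\le e^{-n}\}$ meets $Y$. List them as $n_1>n_2>\cdots$, and define
\[
F_z(y)\coloneqq\prod_l\bigl(1-e^{2n_l}|y-z|^2\bigr)^{R^{2l}} .
\]
This polynomial has size at most $\exp(C\log^5r)$.

On the shell with index $n_l$, the $l$th factor is at most $\exp(-e^{-2}R^{2l})$, the later factors lie in $[0,1]$, and the product of the earlier ones has modulus at most $\exp(2R^{2l-1})$. Hence $|F_z|\le e^{-R^2/10}$ at all points of $Y$ with $|y-z|>e^{-R/4}$. If $|y-z|\le e^{-R/4}$ then $0\le F_z\le1$, and if $|y-z|\le3\rho$ then $1-F_z\le\rho$.

Let $z$ run through a $\rho$-dense subset of $\pi(K\cap X)$ with at most $p(CR)\le R^2$ points, and set
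\[
\chi\coloneqq1-\prod_z(1-F_z)^{10}.
\]
The sets $\pi(K\cap X)$ and $\pi(K\smallsetminus X)$ are at distance at least $e^{-Cr}$. So $\chi$ is uniformly within $2\rho^{10}$ of the required constants on their $2\rho$-neighbourhoods. Markov's inequality on balls of radius $\rho$ costs a factor $(\deg\chi)^2/\rho$ for each derivative, which gives the $C^2$ estimate.
\end{proof}

\begin{lemma}\label{balanced}
Let $r$ be large and $t\ge t(r)\coloneqq\lceil\exp(\log^7r)\rceil$. In every closed walk of $\cG_t$, each word $U$ of length $r$ has frequency exactly $\mu[U]$.
\end{lemma}

\begin{proof}
It suffices to consider $t=t(r)$ and simple cycles. If $\nu$ is the measure of a simple cycle, then Lemma~\ref{local} and \eqref{moments} give
\[
|\nu[U]-\mu[U]|\le2e^{-r^2}+\exp\bigl(C\exp(\log^6r)\bigr)\theta^t<\frac1{2p(t)^2}.
\]
The number $\nu[U]$ is rational, with denominator at most $p(t)$. So it is the same for all simple cycles. The circulation on $\cG_t$ defined by $\mu$ is a convex combination of those of simple cycles, so the common value is $\mu[U]$.
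\end{proof}

\begin{cor}\label{ends}
In case (D), every word $W$ of $K$ of length $m$ satisfies $c(W)\le Cm\max\{u_0,s_m\}$.
\end{cor}

\begin{proof}
A walk in $\cG_{t(r)}$ decomposes into cycles and at most $p(t(r))$ further edges. So if $F$ depends on $r$ consecutive symbols, then the Birkhoff sums of $F-\int F\dd\mu$ on $K$ are bounded by $2p(t(r))\|F\|_\infty$. Since $\sum_r\theta^rp(t(r))<\infty$, the corresponding sums are bounded for every H\"older function $F$. Applying this to $\log\|\Df f|_{E^s}\|+\log\|\Df f|_{E^u}\|$ shows that $\log(s_nu_n)$ is an affine function of $n$, up to a bounded error. Hence $s_nu_n\le C\max\{u_0,s_m\}$.
\end{proof}

We next show that equal frequencies cannot persist all the way up to length $t$, and that their first failure produces a closed exchange.

\begin{prop}\label{closed}
There are words $W'$ of $K$ of arbitrarily large length $m$, and integers $k$, $\ell$, $L$ with
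\[
2\le k\le\log m,\qquad \ell\ge\exp\bigl((\log\log m)^2\bigr),\qquad \tfrac13\exp(\log^8\ell)\le L\le m,
\]
such that $W'$ carries an $L$-closed $k$-exchange whose pasts are distinguished by their last $2\ell$ symbols, and whose futures are distinguished by their first $2\ell$ symbols.
\end{prop}

\begin{proof}
\emph{Step 1. An unbalanced cycle.} Write $t'\coloneqq t-\lceil t^{2/3}\rceil$. Suppose that, for all large $t$, a shortest cycle of $\cG_t$ gives the frequency $\mu[U]$ to each word $U$ of length $t'$. Its projection to $\cG_{t'}$ then uses every edge, so it visits a right-special vertex twice. Hence the shortest cycle of $\cG_{t'}$ is at most half as long. Iterating, we obtain $p(t)\ge\exp(t^{1/3}/C)$, contrary to Proposition~\ref{thin}.

So for arbitrarily large $t$ there is a cycle of $\cG_t$, with measure $\nu$, such that $\tau(U)\coloneqq\nu[U]-\mu[U]$ is nonzero for some word $U$ of length $t'$. Take a shortest word on which $\tau$ is nonzero. Let its length be $d+2$, and let $W$ be obtained from it by deleting the first and last symbols. Then $d+t^{2/3}\le t$, and $d\to\infty$ as $t\to\infty$ by Lemma~\ref{balanced}. All the words below have length at most $t$, so those with $\tau\ne0$ are words of $K$.

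\smallskip
\emph{Step 2. A range of scales without branching.} Place $W$ at $[0,d)$, and set $h\coloneqq\lfloor\sqrt d\rfloor$ and $W''\coloneqq W_{[h,d-h)}$. For each left-special word $VW''$ with $|V|\le2h$, record its starting position. For each right-special word $W''V$ with $|V|\le2h$, occupying $[h,e)$ say, record $e-d$. By Lemma~\ref{tree} and Proposition~\ref{thin}, the number of these special words is $o(\log\log\log d)$.

Define $\ell_0\coloneqq\lceil\exp((\log\log d)^2)\rceil$ and $\ell_{i+1}\coloneqq\lceil\exp(\log^8\ell_i)\rceil$. For some $i=o(\log\log\log d)$, no recorded number has modulus in $[\ell_i,\ell_{i+1})$. Since $\log\log\ell_{i+1}\le9^{i+1}\log\log\ell_0=o(\log\log d)$, we have $\ell_{i+1}\le h$. Set
\[
\ell\coloneqq\ell_i,\qquad L\coloneqq\lfloor\ell_{i+1}/2\rfloor,\qquad W'\coloneqq W_{[\ell,d-\ell)} .
\]

We claim that $\tau(AW')=0$ for every word $A$ of length $L$. If not, take a shortest subword of $AW'$ on which $\tau$ is nonzero, and let $V$ be obtained from it by deleting the last symbol. Then $|V|>d$. Also $\tau(V)=0$, so $\tau$ is nonzero on a second right extension of $V$, and $V$ is right-special. Let $e$ be the position just after the end of $V$. Since $V$ lies within $[\ell-L,d-\ell)$, we have $-L\le e-d\le-\ell$. The suffix $W_{[h,e)}$ of $V$ is right-special and extends $W''$, so $e-d$ was recorded. This contradicts the choice of $i$, and proves the claim. In the same way, $\tau(W'B)=0$ for every word $B$ of length $L$.

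\smallskip
\emph{Step 3. The exchange.} The matrix $\bigl(\tau(AW'B)\bigr)_{|A|=|B|=L}$ thus has zero row and column sums. It is not zero, since the nonzero value of $\tau$ chosen in Step~1 is a sum of some of its entries. Its support, viewed as a bipartite graph, has no vertex of degree one, and so contains a simple cycle. That is, there are $k\ge2$ distinct words $A_j$ and $k$ distinct words $B_j$, $j\in\Z/k\Z$, such that all $A_jW'B_j$ and $A_jW'B_{j+1}$ are words of $K$. Extending each $A_jW'B_j$ to a point of $K$ gives an $L$-closed $k$-exchange.

Let $V$ be the longest common suffix of two of the words $A_j$. Then $VW'$ is left-special, so its starting position $\ell-|V|>-L$ was recorded. It therefore exceeds $-\ell$, which means that $|V|<2\ell$. The futures are treated symmetrically. Finally, these words $V$ are the branching nodes of a tree with $k$ leaves, so $k=o(\log\log\log d)$.
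\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thmD}]
Let $\Gamma$ be an exchange given by Proposition~\ref{closed}, with $m$ large. By Lemma~\ref{sign},
\begin{equation}\label{small}
|\Gamma(\phi)|\le Ck\theta^Lc(W').
\end{equation}

We apply Lemma~\ref{detect} with $2\ell$ in place of $\ell$, and with $r=\ell^2$. Hypothesis (ii) holds by Lemma~\ref{powers}, and hypothesis (iii) by Corollary~\ref{ends}. We obtain a coordinate $y$ and a cylinder $X$ with
\[
|\Gamma(y1_X)|\ge e^{-2C_0\ell}c(W').
\]
Let $\chi$ be the polynomial given by Lemma~\ref{local} for $X$, with $2\ell^2$ in place of $r$, so that $\rho=e^{-4\ell^4}$.

Every shift of $a_iW'b_i$ or $a_iW'b_{i+1}$ agrees on $[-m/3,m/3]$ with a point of $K$, and $\ell^4=o(m)$. So all points at which $\Gamma$ evaluates a function lie within $\rho/2$ of a point of $\pi(K)$ with the same value of $1_X$. On the $\rho$-neighbourhood of $\pi(K)$, regard $1_X$ as a locally constant function, and multiply $y(\chi-1_X)$ by a cutoff function of $C^2$ norm at most $C\rho^{-2}$ that equals $1$ on the $\rho/2$-neighbourhood. Lemma~\ref{upper} then gives
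\[
|\Gamma(y\chi)-\Gamma(y1_X)|\le Ck\rho^5c(W').
\]
The polynomial $y\chi$ has size at most $\exp(\log^7\ell)$. By \eqref{norm},
\[
\|\Gamma\|\ge\exp\bigl(-C\exp(\log^7\ell)\bigr)c(W').
\]

By Proposition~\ref{thin}, the words of $K$ belong to a set (L4), for which $2k\kappa(m)\le\ell$. Since $L\le m$, Lemma~\ref{BC} and \eqref{small} yield
\[
\exp\bigl(-\ell-C\exp(\log^7\ell)\bigr)\le Ck\theta^L .
\]
This is impossible for large $m$, because $L\ge\frac13\exp(\log^8\ell)$ and $k\le\ell$.

The assumption made at the start of Section~\ref{sec:complexity} is therefore false: $\mu$ is periodic. By Lemma~\ref{locking}, $\phi\in\Lock\bigl(f,C^1(M,\R)\bigr)$.
\end{proof}

\section{Individual and joint locking: proof of Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}}\label{sec:ABC}

\begin{proof}[\bf Proof of Theorems~\ref{thmA} and~\ref{thmB}]
In \eqref{xi}, take $\Theta$ to be twice the constant in Definition~\ref{admissible}. The series then converges in $\cP$, uniformly in the coefficients, so the law of $\xi$ is a compactly supported probability measure on $\cP$. The set $\cP\cap\Lock\bigl(f,C^1(M,\R)\bigr)$ is open in $\cP$, and it is prevalent by Theorem~\ref{thmD}. It is also dense: for $\phi_0\in\cP$ and $\ve>0$, it almost surely contains $\phi_0+\ve\xi=\ve(\ve^{-1}\phi_0+\xi)$. Since it is contained in the open set $\Lock(f,\cP)$, the theorems follow.
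\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thmC} and Corollary~\ref{families}]
By \cite[Theorems~A and~B]{HHJL26}, the set of pairs $(f,\phi)$ with $\phi\in\Lock\bigl(f,C^1(M,\R)\bigr)$ is open in the product of $C^1(M,\R)$ with either the space of $C^1$ Axiom~A diffeomorphisms with no cycles, or the space of hyperbolic rational maps of a given degree. In cases (i) and (ii), its intersection with $\cF\times\cP$ is therefore open. By the previous proof, this intersection is dense in every fibre $\{f\}\times\cP$. Case (iii) follows from case (ii) in the same way, since hyperbolic parameters are open and dense in $[-2,1/4]$ by \cite{GS97,Ly97}.

For the corollary, the set of $(s,(\omega_\alpha))$ with $\phi_s+\xi\in\Lock\bigl(f_s,C^1(M,\R)\bigr)$ is open, and its section at each $s$ has full probability by Theorem~\ref{thmD}. It remains to apply Fubini's theorem.
\end{proof}

\appendix
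\section{Proof of the distortion estimates}\label{app}

To each symbol we attach an exponential chart, based at a point in the image of its cylinder. Differences of points are computed in these charts. Let $F$ be a $C^2$ map, and let $z_{ij}$, $i,j\in\{1,2\}$, be points with $|z_{1j}-z_{2j}|\le s$ and $|z_{i1}-z_{i2}|\le u$. Then
\begin{equation}\label{four}
F(z_{11})-F(z_{12})-F(z_{21})+F(z_{22})=T(z_{11}-z_{12}-z_{21}+z_{22})+O(\|F\|_{C^2}\,su),
\end{equation}
where $T$ is the average of $\Df F$ over the segment $[z_{12},z_{11}]$.

In case (D), let $T_n$ be any average of $\Df f$ over the convex hull of the image of the $n$th one-symbol cylinder along a word. Since these cylinders are small, the sequence $(T_n)$ satisfies uniform cone conditions (cf.~\cite[Section~6.2]{KH95}). So if $e_{n+1}=T_ne_n+h_n$ for $n_-\le n<n_+$, then
\begin{equation}\label{dichotomy}
|e_n|\le C\Bigl(\theta^{n-n_-}|e_{n_-}|+\theta^{n_+-n}|e_{n_+}|+\sum_j\theta^{|n-j|}|h_j|\Bigr).
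\end{equation}

\begin{proof}[\bf Proof of Lemma~\ref{upper}]
A $k$-exchange is the termwise sum of the $2$-exchanges with pasts $a_i,a_1$ and futures $b_i,b_{i+1}$. So for the first assertion we may assume that $k=2$. The terms with $n<0$ total $O(u_0\|\psi\|_{C^1})$, and in case (R) there are no others. In case (D), the terms with $n\ge m$ total $O(s_m\|\psi\|_{C^1})$. For $0\le n<m$, set
\[
d_n\coloneqq\pi_n(a_1Wb_1)-\pi_n(a_1Wb_2)-\pi_n(a_2Wb_1)+\pi_n(a_2Wb_2).
\]
By \eqref{sizes} and \eqref{four}, $d_{n+1}=T_nd_n+O(s_nu_n)$, while $|d_0|\le Cu_0$ and $|d_{m-1}|\le Cs_m$. Hence \eqref{dichotomy} gives
\begin{equation}\label{defect}
\sum_n|d_n|\le Cc(W).
\end{equation}
Applying \eqref{four} to $\psi$ proves the first assertion. Altering one past or one future changes $\Gamma$ by a $2$-exchange over an extension of $W$ by $L$ symbols. So the second assertion follows from the first and \eqref{cW}.
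\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{ranktwo}]
We may assume that $\|\psi\|_{C^3}\le1$. Write $W=UZV$ and $z\coloneqq|Z|$, and keep $Z$ at the positions $[0,z)$.

\smallskip
\emph{Case (R).} Let $\bq(b)$ be the point $\pi(aZb)$, which does not depend on $a$, read in a chart. These points lie within $Cc(Z)$ of one of them, $\bq_0$ say. Each past $a$ defines inverse branches $f_a^{-n}$ on a disc of fixed radius about $\bq_0$. Set
\[
F_a\coloneqq\sum_{n\ge1}\bigl(\psi\circ f_a^{-n}-\psi(f_a^{-n}(\bq_0))\bigr),\qquad \bp(a)\coloneqq\nabla F_a(\bq_0).
\]
With $F\coloneqq F_{a_1}-F_{a_2}$, we have $\Gamma(\psi)=F(\bq(b_1))-F(\bq(b_2))$. The first $|U|$ terms of the two series cancel. By Koebe's distortion theorem, $\|F\|_{C^2}\le Cc(U)$, where $c(U)=1$ if $U$ is empty. Since $|\bq(b_1)-\bq(b_2)|\le Cc(ZV)$, replacing $F$ by its linear part at $\bq_0$ produces an error of at most $Cc(U)\,c(ZV)\,c(Z)\le C\theta^zc(W)$.

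\smallskip
\emph{Case (D).} We show that $\sum_{n\le z/2}\Gamma_n(\psi)$ has the form $(\bp_1(a_1)-\bp_1(a_2))(\bq_1(b_1)-\bq_1(b_2))$, up to the permitted error, for scalar functions $\bp_1$ and $\bq_1$. The same argument for $f^{-1}$ deals with the terms $n>z/2$, and provides the second components.

Fix a past $a^0$ of $Z$, and two futures $b^0,b^1$ that differ within a bounded number of symbols. Let $n_+\coloneqq\lfloor3z/4\rfloor$, and let $\ve$ denote any quantity of the form $C\theta^z$. For each past $a$, the points $\pi_{n_+}(aZb)$ lie on an unstable arc of length at most $\ve$. Let $\bq_1(b)$ be the signed arclength coordinate of $\pi_{n_+}(a^0Zb)$, scaled so that $\bq_1(b^0)-\bq_1(b^1)=1$. Define
\[
\bp_1(a)\coloneqq\sum_{n\le z/2}\bigl[\psi(\pi_n(aZb^0))-\psi(\pi_n(aZb^1))\bigr].
\]
With $t\coloneqq\bq_1(b_1)-\bq_1(b_2)$, set
\[
v_n(a)\coloneqq\pi_n(aZb_1)-\pi_n(aZb_2),\qquad w_n(a)\coloneqq t\bigl(\pi_n(aZb^0)-\pi_n(aZb^1)\bigr).
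\]

For a hyperbolic set with local product structure on a surface, the local stable holonomies between unstable arcs extend to $C^{1+\alpha}$ diffeomorphisms with uniform bounds, for some $\alpha>0$ (see \cite{PR02}). So the holonomy from the arc of $a^0$ to the arc of $a$ preserves ratios of signed lengths up to a factor $1+O(\ve)$. Backward iteration does the same, by bounded distortion, and the tangent direction varies by $O(\ve)$ along each of the arcs involved. Therefore
\begin{equation}\label{affine}
|v_n(a)-w_n(a)|\le\ve|v_n(a)|\quad\text{for every past $a$ and all $n\le n_+$}.
\end{equation}

Let $F$ be either $\psi$ or the chart expression of $f$. Let $T(a)$ be the average of $\Df F$ over the segment joining $\pi_n(aZb_1)$ to $\pi_n(aZb_2)$, and $T^0(a)$ its average over the segment joining $\pi_n(aZb^0)$ to $\pi_n(aZb^1)$. The increment of $F$ over the first segment, minus $t$ times its increment over the second, is
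\[
E_n^F(a)\coloneqq T(v_n-w_n)+(T-T^0)w_n .
\]
Let $\Delta$ denote the value at $a=a_1$ minus the value at $a=a_2$. The error that we must estimate is $\sum_{n\le z/2}\Delta E_n^\psi$. By \eqref{affine}, $|E_n^\psi(a)|\le\ve|v_n(a)|$, so the terms with $n<-|U|$ total at most $\ve c(W)$.

Now let $-|U|\le n\le n_+$. Let $s_n,u_n$ be the quantities attached to $W$, indexed by the present time variable. Let $W^0$ be the common word for $a_1,a_2,b^0,b^1$, with unstable sizes $u_n^0$. Then $u_n^0\le\ve$ and $u_n\asymp|t|u_n^0$. The last relation holds throughout $W^0$, so $|t|c(W^0)\le Cc(W)$. We have the following estimates:
\begin{align*}
|\Delta T|&\le Cs_n, & |v_n-w_n|&\le\ve u_n,\\
|T-T^0|&\le\ve, & |\Delta w_n|&\le C|t|c(W^0),\\
|\Delta(T-T^0)|&\le Cc(W^0), & |w_n|&\le\ve|t|.
\end{align*}
The bound on $\Delta w_n$ is \eqref{defect}. For $\Delta(T-T^0)$, apply \eqref{four} to the $C^2$ map $\Df F$ at corresponding points of the four segments. The alternating sum of those points is a convex combination of the vectors $d_n$ of two exchanges over $UZ$, so it is $O(c(W^0))$ by \eqref{defect}. The other bounds follow from \eqref{sizes} and \eqref{affine}.

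The product of the two entries in each row is at most $\ve c(W)$. Writing $e_n\coloneqq\Delta(v_n-w_n)$, the product rule for differences gives
\begin{equation}\label{third}
\Delta E_n^F=T(a_1)e_n+O(\ve c(W)).
\end{equation}
For $F=f$ the left side is $e_{n+1}$. Moreover $|e_{-|U|}|\le\ve c(W)$ by \eqref{affine}, and $|e_{n_+}|\le Cc(W)$ by \eqref{defect}. So \eqref{dichotomy} gives $|e_n|\le\ve c(W)$ for $-|U|\le n\le z/2$. Taking $F=\psi$ in \eqref{third} and summing over these $n$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{area}]
Partition $\Sigma$ into cylinders on the coordinates $[-j,j]$, for a large fixed $j$. In the image of each one choose a point, and positively oriented affine coordinates $(y_s,y_u)$ centred there, with unit coordinate vectors along $E^s$ and $E^u$. The images are disjoint compact sets, so there is a smooth function $\psi$ on $M$ that equals $y_sy_u$ near each of them.

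Let $\Gamma$ be a reduced $2$-exchange over a word $W$ of length $m$. For $j\le n<m-j$, its four points at time $n$ lie in the image of one cylinder. Set
\[
v_n^s\coloneqq\pi_n(a_1Wb_1)-\pi_n(a_2Wb_1),\qquad v_n^u\coloneqq\pi_n(a_1Wb_1)-\pi_n(a_1Wb_2).
\]
These are chords of the stable and unstable curves through $\pi_n(a_1Wb_1)$, with lengths $\asymp s_n$ and $\asymp u_n$. They make angles at most $\eta$ with the coordinate axes, where $\eta\to0$ as $j\to\infty$. The gradient of $y_sy_u$ is also $O(\eta)$ near the image of the cylinder. Hence
\[
\Gamma_n(\psi)=(1+O(\eta))\,(\mathrm dy_s\wedge\mathrm dy_u)(v_n^s,v_n^u)+O(\eta|d_n|).
\]
The main term has modulus $\asymp s_nu_n$. Its sign does not depend on $n$, because $f$ preserves orientation. Fix $j$ so large that, by \eqref{defect}, the terms $O(\eta|d_n|)$ can be absorbed. By \eqref{sizes}, the remaining times $n$ contribute at most $C_j\max\{u_0,s_m\}$ to each of $\Gamma(\psi)$ and $c(W)$. Therefore
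\[
|\Gamma(\psi)|\ge c(W)/C-C_j\max\{u_0,s_m\}.
\]
The lemma follows by choosing $\ell_*$ large and rescaling $\psi$.
\end{proof}

\end{document}
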